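\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=22truemm]{geometry}
\usepackage{amsmath,amssymb,mathtools,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\N}{\mathbb{Z}_{\geq 0}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rmd}{rem}

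\begin{document}

\title[The Kac--Wakimoto asymptotic conjecture]{A proof of the Kac--Wakimoto asymptotic conjecture for affine Lie algebras at non-critical level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an irreducible highest weight module of non-critical level over an affine Lie algebra, we write the numerator of the graded character as a finite sum of Gaussian integrals. We deduce that the character is asymptotic to $At^{w/2}e^{\pi g/12t}$, as conjectured by Kac and Wakimoto in 1988. On the way we prove that the coefficients of the Kazhdan--Lusztig polynomials of an affine Weyl group, and of their inverses, are piecewise quasi-polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathfrak g$ be an affine Kac--Moody algebra, twisted or untwisted, with Cartan subalgebra $\mathfrak h$, simple roots $\alpha_0,\dots,\alpha_\ell$, null root $\delta$, Weyl vector $\rho$ and normalized invariant form $(\,,)$, as in \cite{Kac}. For $\lambda\in\mathfrak h^*$ let $L(\lambda)$ be the irreducible module with highest weight $\lambda$. Set $\kappa\coloneqq(\lambda+\rho,\delta)$, which is the level plus the dual Coxeter number. The level is called non-critical if $\kappa\neq0$.

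Fix $D\in\mathfrak h$ such that the $\alpha_i(D)$ are non-negative integers, not all zero. Call $\lambda$ \emph{$D$-dominant} if $\langle\lambda,\alpha_i^\vee\rangle\in\N$ whenever $\alpha_i(D)=0$. This holds exactly when $D$ has finite-dimensional eigenspaces on $L(\lambda)$. For such $\lambda$ and for $t>0$ put $q=e^{-2\pi t}$ and
\begin{equation}
\chi_\lambda(t)\coloneqq\sum_{\mu}\dim L(\lambda)_\mu\, q^{(\lambda-\mu)(D)}.
\end{equation}
For untwisted $\mathfrak g$ and the homogeneous grading $\alpha_i(D)=\delta_{i,0}$, these series include the characters of the simple affine vertex algebras and of their simple ordinary modules. For the principal grading every $\lambda$ is $D$-dominant. Kac and Wakimoto made a general conjecture on the asymptotics of positive energy representations, which for these modules reads as follows.

\begin{conj}[{\cite[Conjecture 1]{KW88}}]\label{conj}
For every $D$-dominant $\lambda$ there are real numbers $A>0$, $w$ and $g$ such that
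\begin{equation}\label{eq:conj}
\lim_{t\to+0}t^{-w/2}e^{-\pi g/12t}\chi_\lambda(t)=A.
\end{equation}
\end{conj}

The triple $(A,w,g)$ is called the asymptotic datum in \cite{AEM}, where it is used to identify $W$-algebras with affine vertex algebras. The conjecture holds for integrable weights \cite{KP} and for admissible weights \cite{KW88}, because their characters are modular. For $\kappa\notin\Q_{\geq0}$ it is elementary, because the character is a finite combination of Verma characters. The difficulty lies with non-admissible weights with $\kappa\in\Q_{>0}$. There the character formula of Kashiwara--Tanisaki \cite{KT} is an infinite alternating sum of inverse Kazhdan--Lusztig polynomials. These have been evaluated for certain modules of negative integer level \cite{KW18,BKK}, and the characters of quasi-lisse vertex algebras are known to satisfy modular differential equations \cite{AK}. To our knowledge the general case has remained open. Our main result is the following.

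\begin{thm}\label{thm:main}
Conjecture \ref{conj} holds for all $\mathfrak g$ and $D$ at every non-critical level. Moreover $w\in\Z$ and $g\in\Q$.
\end{thm}

The method comes from quantum topology. To prove a radial limit conjecture for plumbed three-manifolds, Misteg\aa rd and Murakami \cite{MM}, building on \cite{AM,GMP}, write a partial theta series as the integral of a Gaussian against the rational generating function of its coefficients. They take this integral over a contour shifted away from the poles, and then move the contour through the saddle point. We do the same for the numerator of $\chi_\lambda$, and we meet two new obstacles. The first is that the generating function has to be proved rational. The second is that it may have a pole at the saddle point, and that the whole expansion at that point may vanish.

\subsection{Integral Representation}
A subset of a lattice is a \emph{Presburger set} if it is a finite Boolean combination of rational half-spaces and cosets of sublattices of finite index. A complex function on a lattice is \emph{piecewise quasi-polynomial} if it is a polynomial on each member of a finite partition into Presburger sets. An affine Weyl group is a finite union of cosets of its translation lattice, and we apply these notions coset by coset. The next theorem removes the first obstacle.

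\begin{thm}\label{thm:KL}
Let $P_{x,y}(u)$ and $Q_{x,y}(u)$ be the Kazhdan--Lusztig polynomials and the inverse Kazhdan--Lusztig polynomials of an irreducible affine Weyl group. The coefficients of $u^i$ in $P_{x,y}$ and in $Q_{x,y}$ are piecewise quasi-polynomial functions of $(x,y,i)$. The values $P_{x,y}(1)$ and $Q_{x,y}(1)$ are piecewise quasi-polynomial functions of $(x,y)$.
\end{thm}

Formulas of this shape were known for the spherical and generic polynomials \cite{L80,L83,Kato}, which are tied to the lowest two-sided cell, and in the subregular case studied in \cite{BKK}. Theorem \ref{thm:KL} covers all cells.

For $j\in\Z$ let $d_j$ be the dimension of the $j$-eigenspace of $D$ on the loop algebra $[\mathfrak g,\mathfrak g]/\text{centre}$. The \emph{numerator} of $\chi_\lambda$ is
\begin{equation}
\Theta_\lambda(t)\coloneqq\chi_\lambda(t)\prod_{j\geq1}(1-q^j)^{d_j}.
\end{equation}
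Write $\bm e(x)=e^{2\pi ix}$. Call a function of $x\in\bbC$ \emph{elementary} if, for some $\xi\in\bbC$, it is $\bm e(\xi x)$ or a derivative of order $\geq0$ of $\bm e(\xi x)/(1-\bm e(x))$.

\begin{thm}\label{thm:integral}
Let $\lambda$ be $D$-dominant and of non-critical level. There are an even integer $d$ and finitely many pairs $(S_\nu,G_\nu)$ such that
\begin{equation}\label{eq:integral}
\Theta_\lambda(t)=t^{-d/2}\sum_\nu\int_{(\R+i)^d}e^{-\pi S_\nu(x)/t}\,G_\nu(x)\,dx.
\end{equation}
Here $S_\nu$ is a positive definite rational quadratic form, and $G_\nu$ is a constant multiple of a product $g_1(x_1)\cdots g_d(x_d)$ of elementary functions. Furthermore, there are $c\in\Q_{\geq0}$, $m\in\Z$ and numbers $a_l$ with $a_0\neq0$ such that, as $t\to+0$,
\begin{equation}\label{eq:expansion}
e^{\pi c/t}\,\Theta_\lambda(t)\sim\sum_{l=0}^\infty a_l\,t^{(m+l)/2}.
\end{equation}
\end{thm}

The same argument applies to principal $W$-algebras.

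\begin{cor}\label{cor:W}
Let $M$ be an irreducible highest weight module, of lowest conformal weight $h_M$, over the principal $W$-algebra of a simple Lie algebra at a non-critical level. Then $\tr_Mq^{L_0-h_M}$ satisfies \eqref{eq:conj} for some $A>0$, $w\in\Z$ and $g\in\Q$.
\end{cor}

\begin{rem}
Some comments on scope and sources are in order.
\begin{itemize}
\item The number $c$ can be positive. For the vacuum module of $\widehat{\mathfrak{sl}}_2$ at level $k\in\N$, with the homogeneous grading, it is $1/(2k+4)$. An expansion of $\Theta_\lambda$ in powers of $t$ therefore cannot suffice.
\item The contour argument in Section \ref{sec:integral} is close to Murakami's proof of the modular transformation formula for false theta functions \cite{Mur}. We prove the form we need directly.
\item We prove Theorem \ref{thm:KL} by building the Kazhdan--Lusztig basis with one correction for each value of Lusztig's $a$-function. This imitates the stratum-by-stratum construction of simple perverse coherent sheaves \cite{AB}, which are related to that basis by \cite{Bez}. No result about such sheaves is used.
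\item At the critical level, for untwisted $\mathfrak g$ and the homogeneous grading, $\chi_\lambda$ is a rational function of $q$ times a power of $\prod_j(1-q^j)$ by \cite{A12}, so \eqref{eq:conj} holds there too. We do not treat the remaining critical cases, nor Lie superalgebras.
\end{itemize}
\end{rem}

\subsection{Organization}
Section \ref{sec:pre} states the results we quote on characters and Hecke algebras. Section \ref{sec:tools} introduces two classes of functions, one combinatorial and one analytic. The proofs are in Section \ref{sec:proofs}: Theorem \ref{thm:KL} is proved in Section \ref{sec:generating}, and the other results in Section \ref{sec:integral}.

\section{Characters and Hecke Algebras}\label{sec:pre}

\subsection{The Character Formula}
Let $M(\mu)$ be the Verma module and write $\ch L(\lambda)=\sum_\mu c_\mu\ch M(\mu)$. Let $W(\lambda)$ be the Coxeter group generated by the reflections in the real roots $\alpha$ with $\langle\lambda+\rho,\alpha^\vee\rangle\in\Z$. Put $y\circ\mu=y(\mu+\rho)-\rho$.

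\begin{thm}[{\cite[Theorem 1.1 and Section 2]{KT}}]\label{thm:KT}
Let $\kappa\neq0$. If $\kappa\notin\Q_{>0}$, then only finitely many $c_\mu$ are non-zero. If $\kappa\in\Q_{>0}$, then there are $x\in W(\lambda)$ and a weight $\lambda^+$ with $\lambda=x\circ\lambda^+$ and
\begin{equation}\label{eq:KT}
\ch L(\lambda)=\sum_{y\in W(\lambda)}(-1)^{l(y)-l(x)}Q_{x,y}(1)\ch M(y\circ\lambda^+),
\end{equation}
where the length $l$ and the polynomials $Q_{x,y}$ are those of $W(\lambda)$.
\end{thm}

If $\kappa$ is rational and $\alpha$ is an integral root, then so is $\alpha+n\delta$ for all sufficiently divisible $n$. In that case $W(\lambda)$ is a Euclidean reflection group with no finite factor. It is therefore a product, possibly empty, of irreducible affine Weyl groups. Its translations act by \cite[(6.5.2)]{Kac}
\begin{equation}\label{eq:translation}
\tau_\gamma(\mu)=\mu+(\mu,\delta)\gamma-\Big((\mu,\gamma)+\tfrac12(\gamma,\gamma)(\mu,\delta)\Big)\delta.
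\end{equation}

The roots with $\alpha(D)=0$ form a finite root system $\Delta_D$ with Weyl group $W_D$. Suppose that $\lambda$ is $D$-dominant. In each degree, the product of $\ch L(\lambda)$ and $\prod_{\alpha(D)>0}(1-e^{-\alpha})^{\operatorname{mult}\alpha}$ is a virtual finite-dimensional character of the centralizer of $D$. This product equals $\sum_\mu c_\mu e^\mu/\prod_{\alpha\in\Delta_D^+}(1-e^{-\alpha})$. Weyl's character and dimension formulas give the identity of power series
\begin{equation}\label{eq:numerator}
\Theta_\lambda(t)=\sum_\mu c_\mu\Pi(\mu)\,q^{(\lambda-\mu)(D)},\qquad
\Pi(\mu)\coloneqq\frac1{|W_D|}\prod_{\alpha\in\Delta_D^+}\frac{(\mu+\rho,\alpha)}{(\rho,\alpha)}.
\end{equation}

\subsection{The Affine Hecke Algebra}
Let $\bG$ be a simply connected simple complex group with maximal torus $\bT$, character lattice $X$, root system $\Phi$ and Weyl group $W_0$. Every irreducible affine Weyl group is isomorphic to $W_0\ltimes\Z\Phi$ for some $\bG$. It is enough to prove Theorem \ref{thm:KL} for the extended group $W=W_0\ltimes X$. We write $\tau_\mu\in W$ for the translation by $\mu\in X$, and we take the fundamental alcove in the dominant chamber.

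Let $\cA=\bbC[v^{\pm1}]$. Let $\cH$ be the Hecke algebra of $W$ over $\cA$, with standard basis $T_y$ and relations $(T_s-v)(T_s+v^{-1})=0$. The Kazhdan--Lusztig basis $C_y$ satisfies
\begin{equation}\label{eq:bases}
C_y=\sum_xv^{l(x)-l(y)}P_{x,y}(v^2)\,T_x,\qquad T_y=\sum_x(-v)^{l(x)-l(y)}Q_{x,y}(v^2)\,C_x.
\end{equation}
In both sums the coefficient is $1$ for $x=y$ and lies in $v^{-1}\Z[v^{-1}]$ otherwise. The coefficient of $T_1$ defines a trace $\tr\colon\cH\to\cA$ with $\tr(T_xT_y)=\delta_{xy,1}$.

We use Bernstein's presentation \cite{L89a}. There is a commutative subalgebra $R=\bigoplus_{\mu\in X}\cA\theta_\mu\cong\cA[X]$, with $\theta_\mu=T_{\tau_\mu}$ for dominant $\mu$. We have $\cH=\bigoplus_{u\in W_0}RT_u$, and the centre of $\cH$ is $Z\coloneqq R^{W_0}$. For a simple root $\alpha$ with reflection $s$, the Bernstein relation shows that $\iota_s\coloneqq(1-\theta_{-\alpha})T_s-(v-v^{-1})$ satisfies
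\begin{equation}\label{eq:intertwiner}
\iota_s\theta_\mu=\theta_{s\mu}\iota_s,\qquad \iota_s^2=v^2+v^{-2}-\theta_\alpha-\theta_{-\alpha}.
\end{equation}

\subsection{The Asymptotic Algebra}
Write $C_xC_y=\sum_zh_{x,y,z}C_z$ and let $a(z)$ be the maximum of the degrees of the $h_{x,y,z}$. Let $J$ be the complex vector space with basis $(\bt_x)_{x\in W}$. Define $\bt_x\bt_y$ by declaring the coefficient of $\bt_z$ to be the coefficient of $v^{a(z)}$ in $h_{x,y,z}$. Let $J_a$ be the span of the $\bt_x$ with $a(x)=a$, and let $\cH^{\geq a}$ be the $\cA$-span of the $C_x$ with $a(x)\geq a$. Define $\cA$-linear maps
\[
\sigma\colon J[v^{\pm1}]\to\cH,\qquad\pi_a\colon\cH^{\geq a}\to J_a[v^{\pm1}]
\]
by $\sigma(\bt_x)=C_x$, by $\pi_a(C_x)=\bt_x$ if $a(x)=a$, and by $\pi_a(C_x)=0$ if $a(x)>a$.

\begin{thm}[{\cite{L85,L87}, see also \cite[Chapters 13--15, 18, 20]{L03}}]\label{thm:cells}
The group $W$ has finitely many two-sided cells $c$, and $a$ is finite and constant on each of them. Moreover:
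\begin{enumerate}
\item The polynomial $h_{x,y,z}$ is invariant under $v\mapsto v^{-1}$. Its degree is less than $a(z)$ unless $x,y,z$ lie in one cell.
\item $J$ is the direct product of the unital associative algebras $J_c=\bigoplus_{x\in c}\bbC\bt_x$. The map $\bt_x\mapsto\bt_{x^{-1}}$ is an anti-automorphism, and there is a linear form on $J$ sending $\bt_x\bt_y$ to $\delta_{xy,1}$.
\item Each $\cH^{\geq a}$ is a two-sided ideal, so $\pi_a$ makes $J_a[v^{\pm1}]$ an $\cH$-bimodule. The left action of $\cH$ commutes with right multiplication by $J_a$, and the right action commutes with left multiplication.
\end{enumerate}
\end{thm}

Let $1_a$ be the unit of $J_a$. By (3), an element $f\in\cH$ acts on the left of $J_a[v^{\pm1}]$ as multiplication by $\phi_a(f)\coloneqq\pi_a(f\sigma(1_a))$. The maps $\phi_a$ are the components of Lusztig's homomorphism. Put $\Psi_a\coloneqq\pi_a(\sigma(1_a)^2)$. The second half of (3) gives
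\begin{equation}\label{eq:Psi}
\phi_a(f)=\pi_a(f)\Psi_a\qquad(f\in\cH^{\geq a}).
\end{equation}
For $b\geq1$, part (1) gives
\begin{equation}\label{eq:degrees}
\Psi_b\in(v^b+v^{-b})1_b+\sum_{|i|<b}J_bv^i,\qquad \phi_b(C_x)\in\sum_{|i|<b}J_bv^i\quad\text{if }a(x)<b.
\end{equation}
We write $\phi_c$ and $\Psi_c$ for the components in $J_c[v^{\pm1}]$. As a $Z$-module, $J_c[v^{\pm1}]$ is a subquotient of $\cH$, so it is finitely generated.

The deepest result we use is Lusztig's classification of simple $J$-modules, which rests on \cite{KL}. We need only the central characters.

\begin{thm}[{\cite[Theorems 4.2 and 4.8]{L89b}}]\label{thm:Lusztig}
To each cell $c$ is attached an $\mathfrak{sl}_2$-triple in $\Lie\bG$, with nilpotent orbit $\mathcal O_c$ and cocharacter $h_c\colon\bbC^\times\to\bT$, such that:
\begin{enumerate}
\item $\dim\mathcal O_c=|\Phi|-2a(c)$.
\item For each simple $J_c$-module $E$ there is a semisimple $s_E\in\bG$ centralizing the triple such that, for every class function $z\in\bbC[X]^{W_0}$, the element $\phi_c(z)$ acts on $E[v^{\pm1}]$ as the scalar $z(s_Eh_c(v))$.
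\end{enumerate}
\end{thm}

The various sign conventions in the literature affect only the choice of $s_E$. After conjugating $s_E$ inside the centralizer of $h_c$, we assume from now on that $s_E\in\bT$. This preserves the formula in (2). It also preserves the following consequence of (2): for every $v_0\in\bbC^\times$, the $v_0^2$-eigenspace of $\Ad(s_Eh_c(v_0))$ meets $\mathcal O_c$.

\section{Tools from Lattice Point Counting and Asymptotic Analysis}\label{sec:tools}

\subsection{Tame Families}
For a lattice vector $n$, let $|n|$ be the sum of the absolute values of its coordinates. A \emph{cone} is a set $n_0+\N\gamma_1+\dots+\N\gamma_k$ with $k\geq0$ and linearly independent lattice vectors $\gamma_j$. Every Presburger set is a finite disjoint union of cones \cite{GS,ES}. For $m=(\mu,i)\in X\times\Z$ we call $\theta^m\coloneqq v^i\theta_\mu$ a \emph{monomial}.

\begin{dfn}
A family $f(n)=\sum_mf(n,m)\theta^m\in R$, indexed by $n\in\Z^r$, is \emph{tame} if $f(n,m)$ is piecewise quasi-polynomial and vanishes for $|m|>C(1+|n|)$, for some integer $C$.
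\end{dfn}

The following lemma is standard; compare \cite{Woods}.

\begin{lem}\label{lem:sum}
\textup{(1)} If a piecewise quasi-polynomial function $f(n,m)$ on a product of two lattices vanishes for $|m|>C(1+|n|)$, then $\sum_mf(n,m)$ is piecewise quasi-polynomial.

\textup{(2)} On each member of some finite Presburger partition, a tame family is a finite sum of terms $p(n)\theta^{L(n)}$. Here $p$ is a polynomial over the fraction field of $R$, and $L$ is an affine map which is integral on that member.
\end{lem}

\begin{proof}
We sum over one coordinate at a time. It is thus enough to sum a term $p(n,m)\theta^{L(n,m)}$ over $m\in\Z$, with $(n,m)$ restricted to a Presburger set whose fibres are finite. Split this set according to the residues of all variables modulo a sufficiently divisible $N$, and according to the order of the finitely many bounds on $m$. Each fibre then becomes a progression $m_1(n),m_1(n)+N,\dots,m_2(n)-N$ with affine $m_1$ and $m_2$. There is a polynomial $P$ such that $F=P\theta^L$ satisfies $F(n,m+N)-F(n,m)=p\theta^L$. The sum equals $F(n,m_2(n))-F(n,m_1(n))$, which has the required form. For (1), take $L=0$ and use complex coefficients throughout.
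\end{proof}

By (1), tame families are closed under sums, under products, and under summation over an index $i$ in a range $|i|\leq C(1+|n|)$. They are also closed under multiplication by the indicator function of a Presburger set, and under substitutions which are affine on the members of a finite Presburger partition.

\begin{lem}\label{lem:recurrence}
Let $P(Y)\in Z[Y]$ be a product of $N\geq1$ factors $Y-\theta^{m_k}$. For $n\in\Z$ define $u_j(n)\in Z$ by $Y^n\equiv\sum_{j=0}^{N-1}u_j(n)Y^j$ modulo $P$. Then each $u_j$ is tame.
\end{lem}

\begin{proof}
The definition makes sense for $n<0$ because $P(0)$ is a unit. The series $\sum_{n\geq0}u_j(n)y^n$ is an element of $R[y]$ divided by $\prod_k(1-\theta^{m_k}y)$. The coefficient of $y^n\theta^m$ in the inverse of this product counts the solutions of $\sum n_k=n$, $\sum n_km_k=m$ with $n_k\geq0$. So Lemma \ref{lem:sum}(1) applies. For $n<0$ the same argument works with $-m_k$ in place of $m_k$.
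\end{proof}

\begin{lem}\label{lem:interpolation}
Given finitely many tame families $f$, there are finitely many points $n_j$ and tame families $z_j$ with values in $Z$ such that $f(n)=\sum_jz_j(n)f(n_j)$ for all $n$ and for each of the given $f$.
\end{lem}

\begin{proof}
Partition the index set into cones on which all the given families have the form in Lemma \ref{lem:sum}(2). We may treat one cone at a time, extending the $z_j$ by zero. In the coordinates $n\in\N^k$ of the cone, each term is a polynomial times $\theta^{n_1m_1+\dots+n_km_k}$. A power of $Y-\theta^{m_i}$, applied to the shift operator in the $i$-th coordinate, kills this term. Multiply all these powers and all their $W_0$-conjugates. We get a single $P$ as in Lemma \ref{lem:recurrence} which kills every $f$ in every coordinate. Hence
\[
f(n)=\sum_{j\in\{0,\dots,N-1\}^k}u_{j_1}(n_1)\cdots u_{j_k}(n_k)\,f(j).\qedhere
\]
\end{proof}

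\begin{dfn}
A family in a $Z$-module $M$ is \emph{tame} if it is a finite sum $\sum_jz_j(n)m_j$, where $m_j\in M$ and the $z_j$ are tame families with values in $Z$.
\end{dfn}

Images of tame families under $Z$-linear maps are tame, and tame families lift along surjections. The closure properties listed above carry over, with products taken in any $Z$-algebra. Lemma \ref{lem:interpolation} adds two further properties.

\begin{cor}\label{cor:sub}
\textup{(1)} A tame family in $M$ with values in a submodule $M'$ is tame in $M'$.

\textup{(2)} A family in a free $R$-module of finite rank is tame if and only if its coordinates are tame.
\end{cor}

\begin{proof}
For (1), apply Lemma \ref{lem:interpolation} to the coefficients $z_j$. This expresses the family as a tame combination of finitely many of its own values. For the ``if'' part of (2), apply the lemma to the coordinates. The converse is clear.
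\end{proof}

\subsection{A Quasi-Analytic Class}
Fix $0<\vartheta<\pi/4$ and put $\omega=e^{i\vartheta}$.

\begin{dfn}
Let $\cB$ be the set of functions of $t>0$ of the form
\begin{equation}\label{eq:B}
\Omega(t)=t^{-n}\int_0^\infty e^{-\pi\omega^2r^2/t}\,b(r)\,dr,
\end{equation}
where $n\in\N$ and $b$ is real-analytic on $[0,\infty)$, including at $0$, with $|b(r)|\leq Ce^{Cr}$ for some $C$.
\end{dfn}

Up to the substitution $z=r^2$, the function $b$ is a Borel transform.

\begin{lem}\label{lem:B}
The set $\cB$ is a vector space. It contains $\bbC[t^{\pm1/2}]$ and is stable under division by $t$. Each $\Omega\in\cB$ has an asymptotic expansion in $\bbC((t^{1/2}))$ as $t\to+0$, and this expansion is non-zero if $\Omega\neq0$.
\end{lem}

\begin{proof}
Integration by parts replaces $(n,b)$ by $(n+1,\,2\pi\omega^2r\int_0^rb)$. So any two elements can be written with the same $n$, and $\cB$ is a vector space. For $b=r^j$ the integral is a non-zero multiple of $t^{(j+1)/2}$. By Watson's lemma, the expansion of $\Omega$ is obtained by integrating the Taylor series of $b$ term by term. If the expansion vanishes, so does that Taylor series, and then $b=0$ by analyticity.
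\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{The Generating Function}\label{sec:generating}
We first compare tameness in $\cH$ with the standard basis. The computation of the trace in the next proof is a weak form of Opdam's formula \cite{Opd}, and we follow his argument.

\begin{lem}\label{lem:standard}
\textup{(1)} The family $y\mapsto T_y$ is tame in $\cH$.

\textup{(2)} If $f(n)$ is tame in $\cH$, then the coefficient of $v^iT_y$ in $f(n)$ is a piecewise quasi-polynomial function of $(n,y,i)$.
\end{lem}

\begin{proof}
(1) Each $y$ is uniquely $u\tau_\mu u'$ with $\mu$ dominant, $u,u'\in W_0$, and $u'$ of minimal length in $\mathrm{Stab}_{W_0}(\mu)u'$. The length formula gives $l(y)=l(u)+l(\tau_\mu u')$ and $l(\tau_\mu u')=l(\tau_\mu)-l(u')$. Hence $T_y=T_u\theta_\mu(T_{u'^{-1}})^{-1}$. On the members of a finite Presburger partition of $W$, the elements $u$ and $u'$ are constant and $\mu$ is an affine function of $y$. This proves (1).

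(2) The coefficient of $T_y$ is $\tr(f(n)T_{y^{-1}})$. By (1), Corollary \ref{cor:sub}(2) and Lemma \ref{lem:sum}(1), it suffices to show that $\mu\mapsto\tr(\theta_\mu T_u)$ is tame for each $u\in W_0$.

Write $\mu=\mu_1-\mu_2$ with $\mu_1,\mu_2$ dominant. The element $\theta_{\mu_2}^{-1}T_u$ involves only those $T_y$ with $y^{-1}\in W_0\tau_{\mu'}W_0$ for some dominant $\mu'\leq\mu_2$; see \cite{L83}. So $\tr(\theta_\mu T_u)=0$ unless $\mu\in-\N\Phi^+$. Consequently, for every $f\in\cH$, the function $\mu\mapsto\tr(\theta_\mu f)$ is supported on finitely many translates of $-\N\Phi^+$.

For $x\in W_0$ let $\iota_x$ be the product of the $\iota_s$ along a fixed reduced word for $x$. Conjugating by $\theta_\beta$ shows that $\tr(\theta_\mu\iota_x)$ is invariant under $\mu\mapsto\mu\pm(\beta-x\beta)$. If $x\neq1$, the support condition forces it to vanish.

Let $w_0\in W_0$ be the longest element, and let $\iota'$ be the product along the reverse of its chosen word. By \eqref{eq:intertwiner},
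\[
\iota'\iota_{w_0}=\iota_{w_0}\iota'=F_1\coloneqq\prod_{\alpha>0}(v^2+v^{-2}-\theta_\alpha-\theta_{-\alpha}).
\]
Hence $\tr(\theta_\mu F_1)=\tr(\iota_{w_0}\theta_\mu\iota')=\tr(\theta_{w_0\mu}F_1)$. Since $w_0\Phi^+=-\Phi^+$, this function of $\mu$ has finite support.

The $\iota_x$ are triangular with respect to the $T_x$, and the diagonal entries are products of factors $1-\theta_\alpha$. So some product $F_2$ of such factors satisfies $F_2T_u\in\sum_xR\iota_x$. Therefore $\tr(\theta_\mu F_1F_2T_u)$ has finite support. In other words, the series
\[
\sum_{\mu\in\N\Phi^+}\tr(\theta_{-\mu}T_u)\,\theta_\mu
\]
becomes an element of $R$ when multiplied by $F_1F_2$. Up to a unit, $F_1F_2$ is a product of factors $1-v^j\theta_\alpha$ with $\alpha>0$. Expanding their inverses as geometric series and applying Lemma \ref{lem:sum}(1) gives the tameness.
\end{proof}

Fix a cell $c$ and put $h=h_c$. For $z\in\bbC[X]^{W_0}$ let $z_i$ be the part of $z$ supported on the weights with $\langle\mu,h\rangle=i$. Thus $z(sh(v))=\sum_iz_i(s)v^i$ for $s\in\bT$. Let $B\subset\bbC[X]$ be the algebra generated by all the $z_i$. It contains $\bbC[X]^{W_0}$, so it is finitely generated. Let $\eta$ be the $\cA$-algebra automorphism of $R$ given by $\theta_\mu\mapsto v^{\langle\mu,h\rangle}\theta_\mu$. Then $\eta(Z)\subset B[v^{\pm1}]$, and both $\eta$ and $\eta^{-1}$ preserve tameness.

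\begin{lem}\label{lem:coefficients}
\textup{(1)} There is a homomorphism $\psi$ from $B$ to the centre of $J_c$ whose $\cA$-linear extension satisfies $\psi\circ\eta=\phi_c$ on $Z$. For $b\in B$, the element $\psi(b)$ acts on a simple module $E$ as $b(s_E)$.

\textup{(2)} If $b(n)$ is tame in $R$ with values in $B$, then $\psi(b(n))$ is tame in $J_c[v^{\pm1}]$.

\textup{(3)} Let $f(n)=\sum_if(n,i)v^i$ be tame in $J_c[v^{\pm1}]$, with $f(n,i)\in J_c$. Then $(n,i)\mapsto f(n,i)$ is tame in $J_c[v^{\pm1}]$, and it vanishes for $|i|>C(1+|n|)$, for some $C$.
\end{lem}

\begin{proof}
(1) We claim that the Jacobson radical of $J_c$ is zero. It is a nil ideal by Amitsur's theorem, since $J_c$ has countable dimension over $\bbC$. Let $*$ be the antilinear anti-involution with $\bt_x^*=\bt_{x^{-1}}$. By Theorem \ref{thm:cells}(2), $j^*j=0$ implies $j=0$. Hence a self-adjoint nilpotent element is zero. If $j$ is in the radical, then $j^*j$ is such an element, and so $j=0$.

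By Theorem \ref{thm:Lusztig}, the coefficient of $v^i$ in $\phi_c(z)$ acts on each simple module $E$ as the scalar $z_i(s_E)$. Since the radical is zero, these coefficients are central and satisfy every polynomial relation that holds among the $z_i$. We define $\psi(z_i)$ to be this coefficient.

(2) Lemma \ref{lem:interpolation} gives $\eta^{-1}b(n)=\sum_jz_j(n)\,\eta^{-1}b(n_j)$ with $z_j$ tame in $Z$. Applying $\psi\circ\eta$ yields $\psi(b(n))=\sum_j\phi_c(z_j(n))\,\psi(b(n_j))$.

(3) Since $v^{\pm1}\in Z$, we can write $f(n)=\sum_k\phi_c(z_k(n))j_k$ with $j_k\in J_c$ and $z_k$ tame. Let $b_k(n,i)\in B$ be the coefficient of $v^i$ in $\eta(z_k(n))$. It is tame in $(n,i)$ and vanishes outside a range $|i|\leq C(1+|n|)$. As $f(n,i)=\sum_k\psi(b_k(n,i))j_k$, the claim follows from (2).
\end{proof}

Suppose that $a=a(c)\geq1$. By \eqref{eq:degrees} we can divide by $\Psi_c$ with remainder. That is, each $f\in J_c[v^{\pm1}]$ can be written uniquely as
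\begin{equation}\label{eq:division}
f=f'\Psi_c+\rmd(f),\qquad f'\in J_c[v^{\pm1}],\quad\rmd(f)\in\sum_{-a\leq i<a}J_cv^i.
\end{equation}
The map $\rmd$ commutes with left multiplication by $J_c$.

\begin{lem}\label{lem:division}
If $f(n)$ is tame, then so is the quotient $f'(n)$.
\end{lem}

\begin{proof}
Consider $N=J_c[v^{\pm1}]/J_c[v^{\pm1}]\Psi_c$, which is a finitely generated $B[v^{\pm1}]$-module through $\psi$. We first locate its support. Let $\mathfrak m$ be a maximal ideal in the support. Then $N/\mathfrak mN$ is a non-zero finite-dimensional $J_c$-module on which $v$ acts by some $v_0\in\bbC^\times$. Let $E$ be a simple quotient of it, and put $s=s_E$. By Lemma \ref{lem:coefficients}(1), $\mathfrak m$ is the kernel of evaluation at $(s,v_0)$.

The image $\xi\in E$ of the unit is non-zero and is killed by $\Psi_c$. Let $\cH$ act on $E$ through $\phi_c$. By \eqref{eq:Psi} we have $\cH^{\geq a}\xi=0$. So the central character of $E$, viewed as a maximal ideal $\mathfrak n\subset Z$, lies in the support of $\cH/\cH^{\geq a}$. This module is filtered by the $J_{c'}[v^{\pm1}]$ with $a(c')<a$. For one such cell $c'$, the finite-dimensional algebra $J_{c'}[v^{\pm1}]/\mathfrak nJ_{c'}[v^{\pm1}]$ is therefore non-zero. Let $E'$ be a simple module over it. Comparing central characters, we see that $sh(v_0)$ is conjugate to $s_{E'}h_{c'}(v_0)$. Thus the $v_0^2$-eigenspace $V$ of $\Ad(sh(v_0))$ meets $\mathcal O_{c'}$.

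The subspace of $\Lie\bG$ of $h$-weight $2$ lies in the closure of $\mathcal O_c$, because the centralizer of $h$ has a dense orbit on it through the nilpotent element of the triple. But $\dim\mathcal O_{c'}>\dim\mathcal O_c$ by Theorem \ref{thm:Lusztig}(1). So $V$ is not contained in this subspace. Hence there is $\alpha\in\Phi\cup\{0\}$ with
\[
\langle\alpha,h\rangle\neq2\qquad\text{and}\qquad v_0^{\,2-\langle\alpha,h\rangle}=\alpha(s).
\]
Let $k>0$ be a common multiple of all the non-zero numbers $2-\langle\alpha,h\rangle$. We have shown that there is a finite $W_0$-stable set $\Lambda\subset X$ such that $\prod_{\mu\in\Lambda}(v^k-\theta_\mu)$ lies in every such $\mathfrak m$. By the Nullstellensatz, some power $P(Y)$ of $\prod_{\mu\in\Lambda}(Y-\theta_\mu)$ satisfies $\psi(P(v^k))N=0$.

Let $u_j$ be the families attached to $P$ by Lemma \ref{lem:recurrence}. They take values in $\bbC[X]^{W_0}\subset B$. For $l\in\Z$ and $0\leq i_0<k$ we get
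\[
\rmd(v^{kl+i_0})=\sum_j\psi(u_j(l))\,\rmd(v^{kj+i_0}).
\]
By Lemma \ref{lem:coefficients}(2), the family $i\mapsto\rmd(v^i)$ is tame. By Lemma \ref{lem:coefficients}(3), so is $\rmd(f(n))=\sum_if(n,i)\rmd(v^i)$. Hence $f'(n)\Psi_c$ is tame, and by Corollary \ref{cor:sub}(1) it is tame in the submodule $J_c[v^{\pm1}]\Psi_c$. Right multiplication by $\Psi_c$ is a $Z$-linear isomorphism from $J_c[v^{\pm1}]$ onto this submodule. So $f'(n)$ is tame.
\end{proof}

\begin{prop}\label{prop:canonical}
Let $f(n)$ be tame in $\cH$. Write $f(n)=\sum_iv^if^{[i]}(n)$, where $f^{[i]}(n)$ lies in the complex span of the $C_x$. Then $(n,i)\mapsto f^{[i]}(n)$ is tame.
\end{prop}

\begin{proof}
We first show that $\sigma(j(n))$ is tame whenever $j(n)$ is tame in $J_a[v^{\pm1}]$ and takes values in $J_a$. For each $b>a$ we construct a tame family $g_b(n)\in\cH$ with
\[
g_b(n)\equiv\sigma(j(n))\pmod{\cH^{\geq b}}.
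\]
This suffices, since $\cH^{\geq b}=0$ for large $b$. For $g_{a+1}$ take a tame lift of $j$ along $\pi_a$. Given $g_b$, formula \eqref{eq:Psi} shows that
\[
\phi_b(g_b)=\pi_b\big(g_b-\sigma(j)\big)\Psi_b+\phi_b(\sigma(j)).
\]
The left side is tame. Since $j$ does not involve $v$, the last term has degrees strictly between $-b$ and $b$ by \eqref{eq:degrees}. So this identity is the division \eqref{eq:division}, cell by cell. By Lemma \ref{lem:division}, the family $\pi_b(g_b-\sigma(j))$ is tame. Subtracting a tame lift of it along $\pi_b$ from $g_b$ gives $g_{b+1}$.

Now suppose that $f$ takes values in $\cH^{\geq a}$. We use descending induction on $a$. By Corollary \ref{cor:sub}(1), the family $\pi_a(f(n))=\sum_ij(n,i)v^i$ is tame. By Lemma \ref{lem:coefficients}(3) and the first part of the proof, $\sigma(j(n,i))$ is tame and vanishes outside a range $|i|\leq C(1+|n|)$. Hence $f(n)-\sum_iv^i\sigma(j(n,i))$ is tame. It takes values in $\cH^{\geq a+1}$, so the induction hypothesis applies to it.
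\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:KL}]
By Lemma \ref{lem:standard}(1) and Proposition \ref{prop:canonical}, the family $(y,i)\mapsto T_y^{[i]}$ is tame. The degree conditions in \eqref{eq:bases} have two consequences. First, $T_y^{[0]}=C_y$. Second, the coefficient of $v^iC_x$ in $T_y$ equals the coefficient of $v^0T_x$ in $T_y^{[i]}$. By Lemma \ref{lem:standard}(2), the coefficient of $v^iT_x$ in $C_y$ and the coefficient of $v^iC_x$ in $T_y$ are therefore piecewise quasi-polynomial in $(x,y,i)$. The length function is affine on the members of a finite Presburger partition, so \eqref{eq:bases} gives the first assertion. The second follows by summing over $0\leq i\leq l(y)$ with Lemma \ref{lem:sum}(1).
\end{proof}

By a \emph{partial theta series} we mean a function $\sum_{n\in\N^k}p(n)e^{-\pi tS(n)}$. Here $k\geq0$, $p$ is a complex polynomial, and $S$ is a rational quadratic polynomial with positive definite quadratic part.

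\begin{prop}\label{prop:generating}
Let $\lambda$ be any weight of non-critical level, and let $\Pi$ be any polynomial on $\mathfrak h^*$. Then $\sum_\mu c_\mu\Pi(\mu)q^{(\lambda-\mu)(D)}$ is a finite sum of partial theta series.
\end{prop}

\begin{proof}
If $\kappa\notin\Q_{>0}$, the sum is finite by Theorem \ref{thm:KT}. Let $\kappa\in\Q_{>0}$. In \eqref{eq:KT} write $y=\tau_\gamma u$, with $\gamma$ in the translation lattice of $W(\lambda)$ and $u$ in a finite set of coset representatives. Fix $u$. Inverse Kazhdan--Lusztig polynomials are multiplicative over direct products. So Theorem \ref{thm:KL} and \eqref{eq:translation} show that
\[
\gamma\mapsto(-1)^{l(y)-l(x)}Q_{x,y}(1)\,\Pi(y\circ\lambda^+)
\]
is piecewise quasi-polynomial. By \eqref{eq:translation}, the exponent $(\lambda-y\circ\lambda^+)(D)$ is a quadratic polynomial in $\gamma$, with positive definite quadratic part $\frac12\kappa\,\delta(D)(\gamma,\gamma)$. It takes integer values, so its coefficients are rational. It remains to partition the lattice into finitely many cones on which the displayed function is a polynomial.
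\end{proof}

\subsection{Proof of the Integral Representation}\label{sec:integral}
An elementary function has poles only at integers, and their orders are bounded. It is $O(e^{C|x|})$ outside any fixed neighbourhood of the form $\{\operatorname{dist}(x,\Z)<\varepsilon\}$. For $a\in\R$ let $\Gamma(a)$ be the line $a-\varepsilon+\omega\R$, where $\varepsilon>0$ is so small that $[a-\varepsilon,a)$ contains no integer. By Cauchy's theorem the integrals below do not depend on $\varepsilon$.

\begin{lem}\label{lem:tilted}
Let $S$ be a rational quadratic polynomial on $\R^d$ with positive definite quadratic part. Let $p$ be a polynomial and let $g_1,\dots,g_d$ be elementary. For every $a\in\R^d$, the integral
\[
I(a)=\int_{\Gamma(a_1)\times\dots\times\Gamma(a_d)}e^{-\pi S(x)/t}\,p(x)\prod_jg_j(x_j)\,dx
\]
is a finite sum $\sum_ce^{-\pi c/t}\Omega_c(t)$, with $c\in\Q$, $c\geq\min_{\R^d}S$ and $\Omega_c\in\cB$.
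\end{lem}

\begin{proof}
The integral converges because $\operatorname{Re}\omega^2>0$. We use induction on $d$, the case $d=0$ being trivial. Let $x^*\in\Q^d$ be the minimum point of $S$. Move the lines $\Gamma(a_j)$ to $\Gamma(x_j^*)$ one at a time. Each move crosses finitely many poles $x_j=m\in\Z$. The residue at such a pole is a finite sum of integrals of the same type in $d-1$ variables, multiplied by powers of $1/t$, with $S$ replaced by $S|_{x_j=m}$. By induction it remains to treat $I(x^*)$.

Substitute $x=x^*+\omega y$, and let $S_2$ be the quadratic part of $S$. Each $y_j$ now runs just above the real axis. Choose $N$ at least as large as the orders of the poles. Then $e^{\pi S(x^*)/t}I(x^*)$ equals
\[
\big\langle U,\ e^{-\pi\omega^2S_2(y)/t}H(y)\big\rangle,\qquad U=\prod_j(y_j+i0)^{-N},
\]
where $H$ is holomorphic and exponentially bounded on a tube around $\R^d$. The tempered distribution $U$ is homogeneous of degree $-Nd$.

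Write $H=H_0+H_1$, where $H_0$ is a Taylor polynomial of high order at the origin. By homogeneity, $H_0$ contributes an element of $\bbC[t^{\pm1/2}]$. For $H_1$ we use polar coordinates with respect to the ellipsoid $\Sigma=\{S_2=1\}$, as in the computation of the Borel transform in \cite{MM}. Since $U$ is homogeneous, there is a distribution $U_\Sigma$ on $\Sigma$ such that
\[
\langle U,\varphi\rangle=\int_0^\infty r^{d-1-Nd}\,\big\langle U_\Sigma,\varphi(r\,\cdot)\big\rangle\,dr
\]
for test functions supported away from the origin \cite[Section 3.2]{Hor}. By continuity the formula holds for all Schwartz functions vanishing to sufficiently high order at the origin. So the contribution of $H_1$ has the form \eqref{eq:B}, with $n=0$ and
\[
b(r)=r^{d-1-Nd}\big\langle U_\Sigma,H_1(r\,\cdot)\big\rangle.
\]
The pairing is holomorphic in $r$ on a strip around $\R$. It vanishes to high order at $r=0$, and it is exponentially bounded by Cauchy's estimates. Hence this contribution lies in $\cB$.
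\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
By \eqref{eq:numerator} and Proposition \ref{prop:generating}, $\Theta_\lambda$ is a finite sum of partial theta series. Choose an even $d$ larger than all their ranks $k$. In one of these series, complete the square:
\[
S(n)=(n+\xi)^TK(n+\xi)+\beta.
\]
Extend $K$ to size $d$ by an identity block, extend $\xi$ by $(\sqrt\beta,0,\dots,0)$, and extend $n$ by zeros. This absorbs $\beta$. For all $m\in\bbC^d$ we have
\[
e^{-\pi t\,m^TKm}=(t^d\det K)^{-1/2}\int_{(\R+i)^d}e^{-\pi x^TK^{-1}x/t}\,\bm e(m^Tx)\,dx.
\]
Take $m=n+\xi$, multiply by $p(n)$ and sum over $n$. On the contour $|\bm e(n^Tx)|=e^{-2\pi|n|}$, so we may sum under the integral sign. Expanding $p$ in powers of $n+\xi$ shows that $\sum_np(n)\bm e((n+\xi)^Tx)$ is a linear combination of products of elementary functions. This proves \eqref{eq:integral}.

Next we tilt the contour. Since $\operatorname{Re}S_\nu(x)=S_\nu(\operatorname{Re}x)-S_\nu(\operatorname{Im}x)$, we can choose $\vartheta$ and $\epsilon>0$ so small that, for all $\nu$,
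\begin{equation}\label{eq:decay}
\operatorname{Re}S_\nu(x)\geq\epsilon\|x\|^2\quad\text{whenever}\quad\|\operatorname{Im}x\|\leq2\tan\vartheta\,\|\operatorname{Re}x\|.
\end{equation}
Let $M\in\frac12+\Z$ be large and put $\Gamma=-M+\omega\R$. Let $\Gamma'$ be the contour that follows $\Gamma$ until it meets $\R+i$, and then follows $\R+i$ to the right. There is no pole between $\Gamma$ and $\Gamma'$. By \eqref{eq:decay} and Cauchy's theorem, the integrals over $\Gamma^d$ and $(\Gamma')^d$ agree.

The contours $(\Gamma')^d$ and $(\R+i)^d$ differ only at points where $\operatorname{Re}x_j\leq-M+\cot\vartheta$ for some $j$. On both contours $\|\operatorname{Im}x\|\leq\sqrt d+\tan\vartheta\,\|\operatorname{Re}x\|$. For large $M$, these points therefore satisfy $\|x\|\geq M/2$ and the hypothesis of \eqref{eq:decay}. Their contribution is $O(e^{-\pi\epsilon M^2/8t})$ as $t\to+0$.

Apply Lemma \ref{lem:tilted} to the integrals over $\Gamma^d$, and collect the terms with equal exponents. Since $M$ is arbitrary, for every $C>0$ we obtain
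\begin{equation}\label{eq:transseries}
\Theta_\lambda(t)=\sum_{0\leq c\leq C}e^{-\pi c/t}\,\Omega_c(t)+O(e^{-\pi C/t}),
\end{equation}
where the sum is finite, the $c$ are distinct rationals and $\Omega_c\in\cB$.

It remains to show that some $\Omega_c$ is non-zero. The sequence $d_j$ is even and periodic \cite[Chapter 8]{Kac}. Let $N$ be a period and let $\bar d\in\Q$ be the mean value. For $1\leq j\leq N$ we have the classical formula
\[
\prod_{n\geq0}(1-q^{j+nN})=\frac{\sqrt{2\pi}}{\Gamma(j/N)}\,(2\pi Nt)^{\frac12-\frac jN}\,e^{-\pi/12Nt}\,(1+o(1)).
\]
Since $d_j=d_{N-j}$, it follows that
\begin{equation}\label{eq:product}
\prod_{j\geq1}(1-q^j)^{d_j}=A_0\,t^{-d_0/2}e^{-\pi\bar d/12t}(1+o(1)),\qquad A_0>0.
\end{equation}
As $\chi_\lambda\geq1$, the function $\Theta_\lambda$ is at least as large as this product. Take $C>\bar d/12$ in \eqref{eq:transseries}. Then $\Omega_c\neq0$ for some $c<C$; let $c$ be the least such exponent. By Lemma \ref{lem:B}, $\Omega_c$ has a non-zero asymptotic expansion. All the other terms in \eqref{eq:transseries} are exponentially smaller. This proves \eqref{eq:expansion}.
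\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Dividing \eqref{eq:expansion} by \eqref{eq:product} gives \eqref{eq:conj} with
\[
A=a_0/A_0,\qquad w=m+d_0,\qquad g=\bar d-12c.
\]
The number $A$ is non-zero, and it is positive because $\chi_\lambda$ is.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:W}]
Let $\mathfrak g$ be the untwisted affinization of the given simple Lie algebra, of rank $\ell$, and let $D$ be the homogeneous grading. By Arakawa's character formula \cite[Theorems 7.6.3 and 7.7.1]{A07}, there is a weight $\lambda$ of the given level such that
\[
\tr_Mq^{L_0-h_M}=\prod_{j\geq1}(1-q^j)^{-\ell}\sum_\mu c_\mu\,q^{(\lambda-\mu)(D)}.
\]
By Proposition \ref{prop:generating} with $\Pi=1$, the last sum is a finite sum of partial theta series. The left side is at least $1$. The two preceding proofs now apply with $d_j=\ell$ for all $j$.
\end{proof}

\begin{thebibliography}{GMP16}

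\bibitem[AM22]{AM} J.~E. Andersen and W.~E. Misteg\aa rd, \emph{Resurgence analysis of quantum invariants of Seifert fibered homology spheres}, J. Lond. Math. Soc. 105 (2022).

\bibitem[Ara07]{A07} T. Arakawa, \emph{Representation theory of $W$-algebras}, Invent. Math. 169 (2007).

\bibitem[Ara12]{A12} T. Arakawa, \emph{$W$-algebras at the critical level}, Contemp. Math. 565 (2012).

\bibitem[AEM24]{AEM} T. Arakawa, J. van Ekeren and A. Moreau, \emph{Singularities of nilpotent Slodowy slices and collapsing levels of $W$-algebras}, Forum Math. Sigma 12 (2024).

\bibitem[AK18]{AK} T. Arakawa and K. Kawasetsu, \emph{Quasi-lisse vertex algebras and modular linear differential equations}, Progr. Math. 326 (2018).

\bibitem[AB10]{AB} D. Arinkin and R. Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math. J. 10 (2010).

\bibitem[Bez16]{Bez} R. Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016).

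\bibitem[BKK24]{BKK} R. Bezrukavnikov, V. Kac and V. Krylov, \emph{Subregular nilpotent orbits and characters of modules over affine Lie algebras}, Pure Appl. Math. Q. 20 (2024).

\bibitem[ES69]{ES} S. Eilenberg and M.-P. Sch\"utzenberger, \emph{Rational sets in commutative monoids}, J. Algebra 13 (1969).

\bibitem[GS66]{GS} S. Ginsburg and E. Spanier, \emph{Semigroups, Presburger formulas, and languages}, Pacific J. Math. 16 (1966).

\bibitem[GMP16]{GMP} S. Gukov, M. Mari\~no and P. Putrov, \emph{Resurgence in complex Chern--Simons theory}, arXiv:1605.07615.

\bibitem[H\"or83]{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem[Kac90]{Kac} V.~G. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[KP84]{KP} V.~G. Kac and D.~H. Peterson, \emph{Infinite-dimensional Lie algebras, theta functions and modular forms}, Adv. Math. 53 (1984).

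\bibitem[KW88]{KW88} V.~G. Kac and M. Wakimoto, \emph{Modular invariant representations of infinite-dimensional Lie algebras and superalgebras}, Proc. Natl. Acad. Sci. USA 85 (1988), 4956--4960.

\bibitem[KW18]{KW18} V.~G. Kac and M. Wakimoto, \emph{On characters of irreducible highest weight modules of negative integer level over affine Lie algebras}, Progr. Math. 326 (2018).

\bibitem[KT00]{KT} M. Kashiwara and T. Tanisaki, \emph{Characters of irreducible modules with non-critical highest weights over affine Lie algebras}, in Representations and quantizations (Shanghai, 1998), China Higher Education Press, 2000.

\bibitem[Kat85]{Kato} S. Kato, \emph{On the Kazhdan--Lusztig polynomials for affine Weyl groups}, Adv. Math. 55 (1985).

\bibitem[KL87]{KL} D. Kazhdan and G. Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).

\bibitem[Lus80]{L80} G. Lusztig, \emph{Hecke algebras and Jantzen's generic decomposition patterns}, Adv. Math. 37 (1980).

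\bibitem[Lus83]{L83} G. Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque 101--102 (1983).

\bibitem[Lus85]{L85} G. Lusztig, \emph{Cells in affine Weyl groups}, Adv. Stud. Pure Math. 6 (1985).

\bibitem[Lus87]{L87} G. Lusztig, \emph{Cells in affine Weyl groups II}, J. Algebra 109 (1987).

\bibitem[Lus89a]{L89a} G. Lusztig, \emph{Affine Hecke algebras and their graded version}, J. Amer. Math. Soc. 2 (1989).

\bibitem[Lus89b]{L89b} G. Lusztig, \emph{Cells in affine Weyl groups IV}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 36 (1989).

\bibitem[Lus03]{L03} G. Lusztig, \emph{Hecke algebras with unequal parameters}, CRM Monograph Series 18, Amer. Math. Soc., 2003.

\bibitem[MM24]{MM} W.~E. Misteg\aa rd and Y. Murakami, \emph{A proof of the radial limit conjecture for Costantino--Geer--Patureau-Mirand quantum invariants}, arXiv preprint, August 2024.

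\bibitem[Mur25]{Mur} Y. Murakami, \emph{A framework for proving quantum modularity: Application to Witten's asymptotic expansion conjecture}, arXiv:2508.21710.

\bibitem[Opd03]{Opd} E.~M. Opdam, \emph{A generating function for the trace of the Iwahori--Hecke algebra}, Progr. Math. 210 (2003).

\bibitem[Woo15]{Woods} K. Woods, \emph{Presburger arithmetic, rational generating functions, and quasi-polynomials}, J. Symb. Log. 80 (2015).

\end{thebibliography}

\end{document}
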